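\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\thin}{\mathrm{thin}}
\newcommand{\bG}{\bar\Gamma}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
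\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{conjA}{Conjecture 1}
\newtheorem*{thmB}{Theorem 2}
\newtheorem*{thmC}{Theorem 3}
\newtheorem*{thmD}{Theorem 4}
\newcommand{\step}[1]{\textit{\textbf{Step #1}}.}

\begin{document}

\title[Finiteness of orthogonal modular varieties]{Vanishing conditions and finiteness of orthogonal modular varieties not of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be the modular variety of an arithmetic group attached to a rational quadratic form of signature $(2,n)$, $n\geq3$. We bound the number of conditions needed to make a cusp form extend to a pluricanonical form in terms of the volume of the thin part of $X$. Together with Benjamini--Schramm convergence of higher rank lattices, this shows that only finitely many such $X$ are not of general type. For congruence groups we also determine the Seshadri constant of the Hodge bundle at a very general point, up to a power of the logarithm of the level.
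\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be a quadratic space over $\Q$ of signature $(2,n)$ with $n\geq3$, and let $D$ be one of the two components of
$$\{[w]\in\mathbb{P}(V_\C):(w,w)=0,\ (w,\bar w)>0\}.$$
Write $\OO^+$ for the subgroup of an orthogonal group that preserves $D$. Let $\Gamma\subset\OO^+(V)$ be an arithmetic subgroup. We always assume $-1\in\Gamma$, so that $\bG:=\Gamma/\{\pm1\}$ acts faithfully on $D$. The \emph{orthogonal modular variety} $X=X_\Gamma:=\Gamma\backslash D$ is Zariski open in a normal projective variety $X^*$ \cite{BB66}. After choosing an isometry $V_\R\cong\R^{2,n}$, we regard $\Gamma$ as a subgroup of $\OO^+(2,n)$ up to conjugacy. The space $V$ is allowed to vary.

The tautological line bundle $\lambda$ on $D$ is the \emph{Hodge bundle}. Its Chern form $\omega$ for the metric $(w,\bar w)$ is an invariant K\"ahler form. We denote its distance function by $d$ and measure volumes by $\omega^n$. For even $k$, the spaces $S_k\subset M_k=H^0(D,\lambda^k)^\Gamma$ of cusp forms and modular forms both have dimension
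\begin{equation}\label{HM}
\vol(X)\,k^n/n!+o(k^n)
\end{equation}
by Hirzebruch--Mumford proportionality \cite{Mu77}, \cite[\S1]{GHS07b}. Let $\bar X$ be a smooth projective model of $X$. Then $X$ is of \emph{general type} if
$$\Vol(K_{\bar X}):=\limsup_{m\to\infty}\,n!\,h^0(\bar X,mK_{\bar X})/m^n$$
is positive. We are concerned with the following finiteness statement.

\begin{conjA}
There are only finitely many pairs $(n,\Gamma)$, with $n\geq3$ and $\Gamma$ taken up to conjugacy, such that $X_\Gamma$ is not of general type.
\end{conjA}

The model for it is Rademacher's conjecture on congruence groups of genus zero, which was proved and extended in \cite{De75}, \cite{Th80}, \cite{LMR06}. For $n=3$, Borisov \cite{Bo99} proved finiteness among the subgroups of $\mathrm{Sp}_4(\Z)$. Particular series of lattices, notably those of polarized K3 surfaces, were treated by Kond\=o \cite{Ko93} and by Gritsenko, Hulek and Sankaran \cite{GHS07a,GHS08}. The strongest general result we know is due to Ma \cite{Ma18}. He proved finiteness for the full groups $\OO^+(L)$ of lattices when $n\geq21$ or $n=17$, and for the stable orthogonal groups when $n\geq9$. He also proved that every $X_\Gamma$ is of general type when $n\geq108$. His method uses cusp forms of weight less than $n$ obtained by lifting, and toroidal compactifications with canonical singularities. Neither is available in general when $n$ is small.

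We use neither. Following the counting method of Tai \cite{Ta82}, we impose vanishing of high order at all fixed loci and all cusps. For $M\geq1$, let $S_k^M\subset S_k$ be the space of forms that vanish there to order $Mk$ (see \S2 for the definition). The new point is that the number of conditions is controlled, uniformly in $V$ and $\Gamma$, by one metric quantity. The \emph{thin part} $X^{\thin}$ is the image in $X$ of
$$\{x\in D: d(x,\gamma x)\leq1\text{ for some }\gamma\in\bG\setminus\{1\}\}.$$

\begin{thmB}
There is a constant $C(n)$ such that for every $\Gamma$ and every $M\geq1$,
$$\limsup_{k\to\infty}\ k^{-n}\dim(S_k/S_k^M)\leq C(n)\,M^n\vol(X^{\thin}).$$
\end{thmB}

This is proved in \S2. The cusps are handled by the Margulis lemma. The fixed loci are handled by the non-divergence estimate of Kleinbock and Margulis \cite{KM98}.

\begin{thmC}
Fix $n\geq3$ and $\delta>0$. For all but finitely many conjugacy classes of $\Gamma$,
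$$(1-\delta)\,n^n\vol(X)\leq\Vol(K_{\bar X})\leq n^n\vol(X).$$
Moreover, Conjecture 1 holds.
\end{thmC}

Theorem 3 is deduced in \S3 from Theorem 2 and the theorem of Abert, Bergeron, Biringer, Gelander, Nikolov, Raimbault and Samet \cite{ABB17} that thin parts are asymptotically negligible in higher rank. Ma's theorem is used only to dispose of $n\geq108$.

In \S4 we give a quantitative complement. Let $\varepsilon(X)$ be the \emph{Seshadri constant} of $\lambda$ at a very general point $x\in X^*$, that is, the infimum of $(\lambda\cdot\Sigma)/\mult_x\Sigma$ over irreducible curves $\Sigma\ni x$. We say that $\Gamma$ has \emph{level} $N$ if there is an integral lattice $L\subset V$ such that $2\det L$ divides $N$, $\Gamma\subset\OO^+(L)$, and $\Gamma$ contains every element of $\OO^+(L)$ congruent to $1$ modulo $N$.

\begin{thmD}
There are positive constants $c_1,c_2$ depending only on $n$ such that, for every $\Gamma$ of level $N$,
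$$c_1(\log N)^{-c_2}\vol(X)^{1/n}\leq\varepsilon(X)\leq\vol(X)^{1/n}.$$
For all but finitely many conjugacy classes of $\Gamma$ in dimension $n$, every curve through a very general point of $X$ has geometric genus at least $1+n\varepsilon(X)/4$.
\end{thmD}

Earlier growth results of this kind concern quotients of large injectivity radius and covers of a fixed variety \cite{HT99}, \cite{DD14}, \cite{Br20}. In Theorem 4 the groups need not be commensurable, and the exponent $1/n$ for $\varepsilon(X)$ is optimal.

\section{Vanishing conditions}

Weights $k$ are always even. We write $A\ll B$ if $A\leq CB$ with $C$ depending only on $n$. Terms $o(k^n)$ may depend on $\Gamma$ and $M$. Put $G=\OO^+(2,n)/\{\pm1\}$ and $\ee(t)=e^{2\pi it}$, and fix a $\Gamma$-stable lattice $L\subset V$. Recall that the pointwise norm $\|f\|$ of a cusp form is bounded on $D$.

Let $I=\Q e\subset V$ be an isotropic line. Choose an isotropic $e'\in V$ with $(e,e')=1$ and put $U=\langle e,e'\rangle^\perp$, which has signature $(1,n-1)$. The section $w=e'+Z-\frac12(Z,Z)e$ trivializes $\lambda$ and identifies $D$ with
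$$\{Z\in U_\C: y:=\im Z\in\cC\},$$
where $\cC$ is a component of the positive cone. We have $(w,\bar w)=2(y,y)$. Up to a factor depending on $n$, the volume form is
\begin{equation}\label{volform}
(y,y)^{-n}\,d(\operatorname{Re}Z)\,dy,
\end{equation}
with Lebesgue measure normalized by the quadratic form. The Hessian of $-\log(y,y)$ in a direction $v$ is $4(v,y)^2/(y,y)^2-2(v,v)/(y,y)$. Hence
\begin{equation}\label{disp}
d(Z,Z+v)\ll(v,y)/(y,y)\qquad(v\in\bar\cC).
\end{equation}
Translation by $v$ is the unipotent element $\exp(v\wedge e)$, where $(v\wedge e)(a)=(a,e)v-(a,v)e$.

The stabilizer $\bG_I$ acts by affine maps and preserves the trivialization. Its translations form a lattice $\Lambda_I\subset U$, and its linear parts form an arithmetic group $\Gamma^I\subset\OO(U)$ preserving $\cC$. A cusp form has an expansion
$$f=\sum_{\xi\in\Lambda_I^\vee\cap\cC}a_I(\xi)\,\ee((\xi,Z)),$$
and $|a_I(\xi)|$ is $\Gamma^I$-invariant. We define $S_k^M$ to be the space of $f\in S_k$ such that
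\begin{enumerate}[(i)]
\item for every $\gamma\in\bG\setminus\{1\}$, the form $f$ vanishes to order at least $Mk$ at every point of the fixed locus $D^\gamma$;
\item for every $I$, we have $a_I(\xi)=0$ whenever $(\xi,v)<Mk$ for some non-zero $v\in\Lambda_I\cap\bar\cC$.
\end{enumerate}

\begin{lemma}\label{mass}
Let $F$ be a symmetric space of non-compact type and $Y$ a quotient of $F$ of finite volume by a discrete group. Let $u\not\equiv-\infty$ be an invariant function on $F$ which is bounded above and is locally the sum of a subharmonic and a smooth function. If $\Delta u\geq-a$ with $a\geq0$, then the positive measure $\Delta u+a$ has mass at most $a\vol(Y)$ on $Y$.
\end{lemma}

\begin{proof}
Convolve the indicator functions of a compact exhaustion of $Y$ with a fixed smooth radial kernel of compact support and mass one on $F$. This gives compactly supported functions $\chi_i$ on $Y$ increasing to $1$, with $\Delta\chi_i$ uniformly bounded and tending to $0$ pointwise. The bounded function $u_j=\max(u,-j)$ satisfies $\Delta u_j\geq-a$, and $\int_Yu_j\Delta\chi_i\to0$ by dominated convergence. So $\Delta u_j+a$ has mass $a\vol(Y)$. These measures converge weakly to $\Delta u+a$.
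\end{proof}

Let $\gamma\in\bG\setminus\{1\}$ have finite order. Then $D^\gamma$ is a connected totally geodesic complex submanifold of $D$, and the centralizer $G_\gamma$ acts transitively on it. The reductive group $G_\gamma$ contains the circle of rotations of the positive plane of any point of $D^\gamma$. Hence the centre of its identity component is compact, and $\bG_\gamma=\bG\cap G_\gamma$ is a lattice in $G_\gamma$ by the theorem of Borel and Harish-Chandra. Put $Y_\gamma=\bG_\gamma\backslash D^\gamma$.

A point $x\in D$ defines a Euclidean structure on $V_\R$, obtained by changing the sign of the form on the complement of the positive plane. Let $\|\cdot\|_x$ be the associated Hilbert--Schmidt norm on $\End(V_\R)$. Put $\g=\mathfrak{so}(V)$ and $\g_\Z=\g\cap\End(L)$.

\begin{lemma}\label{good}
There is $\kappa=\kappa(n)>0$ with the following properties. Call $x\in D$ \emph{good} if $\|A\|_x\geq\kappa$ for all non-zero $A\in\g_\Z$.
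\begin{enumerate}[(a)]
\item For every $\gamma\neq1$ of finite order, the good points make up at least half of the volume of $Y_\gamma$. If $D^\gamma$ is a point, it is good.
\item If $x$ is good, then $\#\{\gamma\in\bG:d(x,\gamma x)\leq2\}\ll1$.
\end{enumerate}
\end{lemma}

\begin{proof}
\step{I} For a $\Q$-subspace $E\subset\g$, let $c_x(E)$ be the covolume of $E\cap\g_\Z$ for $\|\cdot\|_x$, with $c_x(0)=1$. We claim that there is $\rho=\rho(n)>0$ such that, if $E$ is $\gamma$-stable and $c_x(E)$ is constant on $D^\gamma$, then this constant is at least $\rho$.

We use the convexity argument of Kempf and Ness. The function $\log c_x(E)$ extends to the symmetric space $\mathcal{P}$ of all Euclidean structures on $V_\R$. There it is smooth and geodesically convex, being the logarithm of the norm of a vector $\nu\in\bigwedge^{\dim E}\End(L)$. Duality with respect to the quadratic form is an isometric involution $\iota$ of $\mathcal{P}$ whose fixed locus is $D$. Our function is invariant under $\gamma$. It is also invariant under $\iota$, because taking adjoints acts on $\g$ by $-1$. Its gradient at $x\in D^\gamma$ is therefore fixed by $\gamma$ and $\iota$, so it is tangent to $D^\gamma$, so it is zero. Thus $x$ is a global minimum on $\mathcal{P}$.

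It follows that $0$ is not in the closure of $\GL(V_\R)\nu$. Hence $\nu$ is not in the null cone, since a real vector in the null cone is contracted to $0$ by a real one-parameter subgroup \cite{Ke78}. In a basis of $L$, the null cone is defined by finitely many homogeneous $\GL_{n+2}$-invariant polynomials with integer coefficients, which depend only on $n$ and $\dim E$. For one of them, say $p$, we get $1\leq|p(\nu)|\ll c_x(E)^{\deg p}$. This proves the claim.

\step{II} Let $H$ be the group generated by the transvections along $D^\gamma$. It is connected semisimple without compact factors (trivial if $D^\gamma$ is a point), normal in $G_\gamma$, and transitive on $D^\gamma$. If $E_\R$ is $H$-stable, then $c_x(E)$ is constant on $D^\gamma$. Among all such $E$ the minimum of this constant is attained. By the inequality
$$c_x(E+E')\,c_x(E\cap E')\leq c_x(E)\,c_x(E'),$$
a sum of minimizers is a minimizer. The largest minimizer is thus $\gamma$-stable, and Step I gives
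\begin{equation}\label{Hstable}
c_x(E)\geq\rho\quad\text{for all $x\in D^\gamma$ and all $E$ with $E_\R$ stable under $H$.}
\end{equation}
This proves (a) when $D^\gamma$ is a point, for any $\kappa\leq\rho$.

\step{III} The estimate of \cite[Thm.~5.2, Prop.~3.2]{KM98} reads as follows. Let $\Phi:\R^s\to\GL_l(\R)$ be a polynomial map, $B\subset\R^s$ a ball, and $0<\kappa\leq\rho\leq1/l$. Suppose that $\sup_B\covol(\Phi(t)\Lambda)\geq\rho$ for every primitive subgroup $\Lambda\subset\Z^l$. Then the proportion of $t\in B$ for which $\Phi(t)\Z^l$ has a non-zero vector shorter than $\kappa$ is at most $C(\kappa/\rho)^\alpha$, where $C,\alpha>0$ depend only on $l$, $s$ and $\deg\Phi$.

Choose unipotent one-parameter subgroups $u_1,\dots,u_s$ generating $H$, with $s\leq\dim G$, and put $u(t)=u_1(t_1)\cdots u_s(t_s)$. Fix $x_0\in D^\gamma$ and $h\in G_\gamma$. We apply the estimate to the lattices $\Ad(u(t)h^{-1})\g_\Z$ with the norm $\|\cdot\|_{x_0}$.

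If the covolume of the sublattice attached to $E$ is bounded in $t$, then every $u_i$ fixes the top exterior power of $\Ad(h^{-1})E_\R$. In that case $E_\R$ is $H$-stable and (\ref{Hstable}) applies. Only finitely many $E$ have covolume less than $\rho$ at $t=0$, so the hypothesis holds on all sufficiently large balls centred at $0$. For suitable $\kappa=\kappa(n)$, the point $hu(t)^{-1}x_0$ is then good for at least half of the $t$ in such a ball. Integrate over $h\in\bG_\gamma\backslash G_\gamma$ and let the radius tend to infinity. Right invariance of the measure and Fatou's lemma give (a).

\step{IV} In an orthonormal basis for $x$, the elements in (b) lift to a fixed compact set of invertible matrices. If there are too many, then some $\gamma\in\Gamma\setminus\{1\}$ is very close to the identity. Its characteristic polynomial is integral, so $\gamma$ is unipotent. Then $(n+1)!\log\gamma$ is a non-zero element of $\g_\Z$ of norm less than $\kappa$, and $x$ is not good.
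\end{proof}

\begin{thmB}
There is a constant $C(n)$ such that for every $\Gamma$ and every $M\geq1$,
$$\limsup_{k\to\infty}\ k^{-n}\dim(S_k/S_k^M)\leq C(n)\,M^n\vol(X^{\thin}).$$
\end{thmB}

\begin{proof}
Modulo $\Gamma$ there are finitely many elements of finite order and finitely many rational isotropic subspaces. We count the conditions (i) in Step I, and the conditions (ii) in Steps II--IV.

\step{I} For each conjugacy class of $\gamma\neq1$ of finite order, choose a maximal $1$-separated subset $A_\gamma$ of the good part of $Y_\gamma$. The unit balls around $A_\gamma$ cover the good part, so Lemma \ref{good}(a) gives
\begin{equation}\label{net}
\vol(Y_\gamma)\ll\#A_\gamma.
\end{equation}
Consider the open balls of radius $1/2$ in $X$ around the images of all the chosen points. They lie in $X^{\thin}$, and each has volume $\gg1$ by Lemma \ref{good}(b).

These balls have bounded overlap. Indeed, those containing the image of $z\in D$ are represented by pairs $(\gamma',x')$ with $x'\in D^{\gamma'}$ good and $d(x',z)<1/2$. Fix one such point $x_1$. Every $\gamma'$ moves $x_1$ by less than $2$, which leaves $\ll1$ possibilities for $\gamma'$. By separation, each $\gamma'$ accounts for only one chosen point. Therefore
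\begin{equation}\label{total}
\sum_\gamma\#A_\gamma\ll\vol(X^{\thin}).
\end{equation}

We claim that, for a suitable $C_1=C_1(n)$, a cusp form $f$ vanishing to order at least $(1+C_1)Mk$ at all the chosen points satisfies (i). This is clear at isolated fixed points. Suppose that $\dim D^\gamma>0$ and that $f$ has order $j<Mk$ along $D^\gamma$. Its leading term along $D^\gamma$ is a non-zero invariant holomorphic section $\sigma$ of $\lambda^k\otimes\mathrm{Sym}^j\Omega^1_D|_{D^\gamma}$. Its norm is bounded, by the Cauchy estimates. The curvature of this bundle is $\ll k+j\leq2Mk$, so
$$dd^c\log\|\sigma\|+C_2Mk\,\omega\geq0$$
for some $C_2=C_2(n)$.

The section $\sigma$ vanishes to order at least $C_1Mk$ at each point of $A_\gamma$. By Lelong's inequality, the trace measure of the above current has mass $\gg C_1Mk$ on the ball of radius $1/2$ in $D^\gamma$ around such a point. These balls map to $Y_\gamma$ with disjoint images, and with multiplicity $\ll1$ by Lemma \ref{good}(b). Lemma \ref{mass} and (\ref{net}) now give
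$$C_1Mk\,\#A_\gamma\ll Mk\vol(Y_\gamma)\ll Mk\,\#A_\gamma,$$
which is false for large $C_1$. This proves the claim. By (\ref{total}), condition (i) holds on a subspace of codimension $\ll(Mk)^n\vol(X^{\thin})$.

\step{II} Fix $I$, and consider (ii) for $v$ in the open cone. Put
$$\Xi=\{\xi\in\cC:(\xi,v)<1\text{ for some }v\in\Lambda_I\cap\cC\}.$$
The number of conditions is at most the number $n_I(k)$ of $\Gamma^I$-orbits in $\Lambda_I^\vee\cap Mk\,\Xi$.

By reduction theory \cite[Ch.~II, \S4]{AMRT10}, there is a rational polyhedral cone $\Pi\subset\bar\cC$ with $\cC\subset\Gamma^I\Pi$. The set $\Lambda_I\cap\Pi\cap\cC$ is an ideal in the finitely generated monoid $\Lambda_I\cap\Pi$, so it has finitely many generators $v_i$. Hence $\Xi=\Gamma^I\Xi_0$, where
$$\Xi_0=\bigcup_i\{\xi\in\cC:(\xi,v_i)<1\}$$
is bounded. The part of $\Xi_0$ where $(\xi,\xi)\leq\theta$ has Jordan content tending to $0$ with $\theta$. The part of $\Xi$ where $(\xi,\xi)>\theta$ meets a Dirichlet fundamental cone for $\Gamma^I$ in a bounded Jordan measurable set. Counting lattice points in dilates of these two sets and letting $\theta\to0$, we obtain
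$$n_I(k)\leq(Mk)^n\covol(\Lambda_I)\,\mathrm{Leb}(\Gamma^I\backslash\Xi)+o(k^n).$$

Let $\eta=\eta(n)>0$ be a small constant, to be fixed in Step IV, and put
$$\cR_I=\{Z\in D:y/(y,y)\in\eta\,\Xi\}.$$
The inversion $y\mapsto y/(y,y)$ of $\cC$ has Jacobian of absolute value $(y,y)^{-n}$. By (\ref{volform}), $\vol(\bG_I\backslash\cR_I)$ is therefore a constant multiple of $\eta^n\covol(\Lambda_I)\,\mathrm{Leb}(\Gamma^I\backslash\Xi)$. Thus
\begin{equation}\label{count0}
n_I(k)\ll(Mk)^n\vol(\bG_I\backslash\cR_I)+o(k^n).
\end{equation}

\step{III} Now consider (ii) for isotropic $v\in\Lambda_I\cap\bar\cC$, which we may take primitive. Let $J=\langle e,v\rangle$. Translation by $v$ is a generator $T_J$ of $\Gamma\cap\exp(\bigwedge^2J)$. It depends only on $J$, its sign being determined by $\exp(i\log T_J)D\subset D$.

Choose an isotropic $v'\in U$ with $(v,v')=1$. Let $W$ be the complement of $\langle v,v'\rangle$ in $U$, with the positive definite form $Q(a)=-(a,a)/2$. Write $Z=\sigma v+\tau v'+z$ with $z\in W_\C$. Then $D$ is defined by
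$$\tau\in\HH,\qquad h:=\im\sigma-Q(\im z)/\im\tau>0,$$
and $(y,y)=2h\im\tau$. In particular $(v,y)/(y,y)=1/(2h)$.

The stabilizer $\bG_J$ preserves $h$ and commutes with the real translations of $\sigma$. It acts on $\tau$ through a Fuchsian group $\Gamma^J$ of finite coarea $\alpha_J$. The kernel of this action contains the Heisenberg lattice $\mathcal{H}$ of elements acting trivially on $J$ and on $J^\perp/J$. The index is the order of a finite subgroup of $\GL_{n-2}(\Q)$, so it is $\ll1$. The group $\mathcal{H}/\langle T_J\rangle$ acts by $z\mapsto z+a\tau+b$, where $(a,b)$ runs over a lattice $P\subset W_\R^2$.

Expand $f=\sum_{j\geq1}f_j$ with $f_j=\phi_j(\tau,z)\ee(j\sigma)$. The conditions attached to $J$, for all lines $I\subset J$ at once, say that $f_j=0$ for $j<Mk$. Each $f_j$ is $\bG_J$-invariant and has bounded norm. For fixed $\tau$, the function $\phi_j(\tau,\cdot)$ is a section of the $j$th power of a positive line bundle on the torus $W_\C/\{a\tau+b\}$, with norm $|\phi_j|\exp(-2\pi jQ(\im z)/\im\tau)$. By Riemann--Roch, the space of such sections has dimension $\ll j^{n-2}\covol(P)$.

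Suppose $f_j\neq0$. Let $u(\tau)$ be the maximum of $\log\|f_j\|$ over the points above $\tau$ with $h=1$. It is $\Gamma^J$-invariant and bounded above. Up to an additive constant,
$$u(\tau)=\tfrac k2\log\im\tau+\max_{a,b\in W_\R}\bigl(\log|\phi_j(\tau,a\tau+b)|-2\pi jQ(a)\im\tau\bigr).$$
The maximum is effectively over the compact set $W_\R^2/P$, and it is subharmonic. So $\Delta u\geq-k/2$ for the hyperbolic Laplacian.

Fix a non-elliptic point $\tau_0$. If $\phi_j$ is divisible by $(\tau-\tau_0)^s$, then $2\pi s\leq k\alpha_J/2$ by Lemma \ref{mass}. Filter the space of possible $f_j$ by $s$. Each graded piece embeds in the space of sections on the torus over $\tau_0$, so the whole space has dimension $\ll(k\alpha_J+1)j^{n-2}\covol(P)$. The number $n_J(k)$ of conditions attached to $J$ therefore satisfies
$$n_J(k)\ll(Mk)^n\alpha_J\covol(P)+o(k^n).$$

By Shimizu's lemma, the cusp neighbourhoods of area $1$ in $\Gamma^J\backslash\HH$ are embedded and disjoint. Let $\Omega\subset\HH$ be the preimage of the complement of the cusp neighbourhoods of area $1/2$. Then $\Gamma^J\backslash\Omega$ has area at least $\alpha_J/2$, and every parabolic element of $\Gamma^J$ moves every point of $\Omega$ by at least $2\operatorname{arsinh}(1/4)$. Put
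$$\cR_J=\{Z\in D:h>1/\eta,\ \tau\in\Omega\}.$$
The torus over $\tau$ has Lebesgue volume $(\im\tau)^{n-2}\covol(P)$. Integrating (\ref{volform}) gives $\vol(\bG_J\backslash\cR_J)\gg\eta^{n-1}\alpha_J\covol(P)$. Thus
\begin{equation}\label{count1}
n_J(k)\ll(Mk)^n\vol(\bG_J\backslash\cR_J)+o(k^n).
\end{equation}

\step{IV} By (\ref{disp}), each point of $\cR_I$ is moved a distance $\ll\eta$ by a translation $v\in\Lambda_I\cap\cC$, and each point of $\cR_J$ is moved a distance $\ll\eta$ by $T_J$. For small $\eta$ these regions therefore map into $X^{\thin}$.

If $\eta$ is small, the Margulis lemma shows that two such unipotent elements at the same point generate a virtually nilpotent group. Its Zariski closure is connected, nilpotent and generated by unipotent elements, hence unipotent. A non-trivial unipotent subgroup of $\OO(V)$ fixes a non-zero isotropic vector. Otherwise its space of invariants would be non-degenerate, and it would have no invariants on the non-zero orthogonal complement.

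Suppose that $\cR_I$ meets $\cR_{I'}$. If $(v,v)>0$, the only isotropic line in $\ker(v\wedge e)=\langle e,v\rangle^\perp$ is $I$. Hence $I=I'$.

Suppose that $\cR_J$ meets $\cR_{J'}$ with $J\neq J'$. The isotropic vectors fixed by $T_J$ are those of $J$. So we may write $J=\langle e,v_1\rangle$ and $J'=\langle e,v_2\rangle$. Here $(v_1,v_2)\neq0$, because $V$ has no isotropic subspace of dimension $3$. Then $T_{J'}$ preserves $J$ and acts on it as a non-trivial unipotent element, so it defines a parabolic element of $\Gamma^J$. The holomorphic map $\tau:D\to\HH$ has Lipschitz constant $\ll1$ by the Schwarz lemma. Hence this parabolic element moves a point of $\Omega$ a distance $\ll\eta$, which is impossible for small $\eta$.

Fix $\eta=\eta(n)$ accordingly. The sets $\bG_I\backslash\cR_I$, for $I$ modulo $\Gamma$, then embed disjointly in $X^{\thin}$, and so do the sets $\bG_J\backslash\cR_J$. Summing (\ref{count0}) and (\ref{count1}) and adding the bound of Step I proves the theorem.
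\end{proof}

\section{General type}

Let $X^0\subset X$ be the image of the points of $D$ with trivial stabilizer in $\bG$. It is smooth and Zariski open. Take for $\bar X$ a resolution of $X^*$ which contains $X^0$ as the complement of a divisor with normal crossings. Since $K_D\cong\lambda^n\otimes\det$, a modular form of weight $nm$ with $m$ even is an $m$-canonical form on $X^0$.

Fix $r=r(n)\geq1$ such that the $r$th power of every quasi-unipotent element of $\GL_{n+2}(\Z)$ is unipotent.

\begin{prop}\label{extend}
For even $m$, we have $S_{nm}^{\,r}\subset H^0(\bar X,mK_{\bar X})\subset M_{nm}$.
\end{prop}

\begin{proof}
The second inclusion is given by pullback along the meromorphic map $D\dashrightarrow\bar X$. For the first, let $k=nm$ and $f\in S_k^r$. It suffices to extend $f$ across a general point of each boundary divisor. Choose a polydisc $\DD^n$ there, with coordinates $(z,z')$, meeting $X^0$ in $\{z\neq0\}$. Writing $z=\ee(t)$, we obtain a holomorphic lift
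$$\varphi:\HH\times\DD^{n-1}\to D,\qquad\varphi(t+1,z')=\gamma\varphi(t,z'),$$
with $\gamma\in\Gamma$. We will use that a holomorphic map from $\DD^*\times\DD^{n-1}$ to the bounded convex domain $D$ extends to a map $\DD^n\to D$. This already settles the case $\gamma=\pm1$.

Assume $\gamma\neq\pm1$ and fix $z'$. By the Schwarz lemma, the pullback of $\omega$ is dominated by the Poincar\'e metric of $\DD^*\times\DD^{n-1}$. So the coefficient of $f$ with respect to $(dz\wedge dz')^m$ is $O(\|f\|\,|z|^{-m})$. As $k>m$, it is enough to show that
\begin{equation}\label{decay}
\|f\|(\varphi(t,z'))=O\bigl(|z|^k\,\bigl|\log|z|\bigr|^k\bigr)\qquad(z\to0).
\end{equation}
The map $\varphi(\cdot,z')$ is a polarized variation of Hodge structure of weight two with $h^{2,0}=1$. By Borel's lemma \cite[(4.5)]{Sc73}, $\gamma$ is quasi-unipotent. Write $\gamma^r=\exp A$ with $A$ nilpotent, and put $\zeta=\ee(t/r)$.

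If $A=0$, then $\varphi$ extends holomorphically to $\zeta=0$, with value in $D^\gamma$. Condition (i) gives $\|f\|=O(|\zeta|^{rk})$, and (\ref{decay}) follows.

Suppose $A\neq0$. The limit mixed Hodge structure \cite[(6.16)]{Sc73} has $\dim F^2=1$. So the non-trivial Jordan blocks of $A$ are either one block of size $3$ or two blocks of size $2$. In both cases $A\in\bigwedge^2V$ has rank $2$. Being nilpotent, it equals $v\wedge e$ for rational vectors with $(e,e)=(e,v)=0$. In the tube domain of $I=\Q e$, the element $\gamma^r$ is therefore translation by a non-zero $v\in\Lambda_I$, and
$$\varphi(t)=tv/r+\psi(\zeta)$$
with $\psi$ holomorphic on $\DD^*$.

For $\xi\in\Lambda_I^\vee\cap\cC$, the function $\ee((\xi,\varphi))$ of $\zeta$ is bounded, nowhere zero on $\DD^*$, and has winding number $(\xi,v)$. Hence $(\xi,v)\geq0$ and $(\xi,\psi)$ extends across $\zeta=0$. Thus $v\in\bar\cC$ and $\psi$ is holomorphic on $\DD$. Averaging $\im\varphi$ over a period of the line $\im t=r$ shows that $\psi(0)+iv\in D$, because $\cC$ is convex.

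The Fourier series of $f$ converges absolutely and uniformly near $\psi(0)+iv$. By (ii), it involves only $\xi$ with $(\xi,v)\geq rk$. Writing $\varphi(t)=(\psi(\zeta)+iv)+(t/r-i)v$, we see that its value at $\varphi(t)$ is $O(|\zeta|^{rk})$. Since $(y,y)=O((\im t)^2)$, this gives (\ref{decay}).
\end{proof}

\begin{thmC}
Fix $n\geq3$ and $\delta>0$. For all but finitely many conjugacy classes of $\Gamma$,
$$(1-\delta)\,n^n\vol(X)\leq\Vol(K_{\bar X})\leq n^n\vol(X).$$
Moreover, Conjecture 1 holds.
\end{thmC}

\begin{proof}
\step{I} Proposition \ref{extend}, formula (\ref{HM}) and Theorem 2 give the upper bound, and also
\begin{equation}\label{ineq}
\Vol(K_{\bar X})\geq n^n\bigl(\vol(X)-n!\,C(n)\,r^n\vol(X^{\thin})\bigr).
\end{equation}
It remains to show that
\begin{equation}\label{BS}
\vol(X_{\Gamma_i}^{\thin})/\vol(X_{\Gamma_i})\to0
\end{equation}
for any sequence of pairwise non-conjugate groups $\Gamma_i$. We are free to pass to subsequences.

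\step{II} The identity component $G^\circ$ is simple, centre-free and of real rank two, so it has property (T). By \cite[Thm.~1.5]{ABB17}, any sequence of pairwise non-conjugate lattices $\Lambda_i\subset G^\circ$ has the following property. For every $R>0$, the points moved a distance at most $R$ by some non-trivial element of $\Lambda_i$ occupy a proportion of $\Lambda_i\backslash D$ that tends to $0$. The lattices may have torsion and need not be cocompact.

A lattice in $G^\circ$ has finite index in its normalizer in $G$. We may therefore assume that the groups $\Lambda_i=\bG_i\cap G^\circ$ are pairwise non-conjugate. This proves (\ref{BS}) for the contribution of the elements of $G^\circ$.

\step{III} We now treat the elements outside $G^\circ$, which include the reflections when $n$ is even. Let $\mu_i$ be the law of $g^{-1}\bG_ig$ for a random $g\in\bG_i\backslash G$. This is a conjugation invariant probability measure on the compact Chabauty space of closed subgroups of $G$. Assume that $\mu_i\to\mu$ weakly.

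Meeting a given relatively compact open subset of $G^\circ\setminus\{1\}$ is an open condition on subgroups. By Step II, $\mu$-almost every subgroup thus meets $G^\circ$ trivially. As $[G:G^\circ]\leq2$, it is trivial or of the form $\{1,s\}$. The second case defines a finite conjugation invariant measure on $G\setminus\{1\}$.

For a unipotent $u\in G^\circ$, the matrix $\Ad(u^jsu^{-j})$ is polynomial in $j$. By Poincar\'e recurrence it is constant for almost every $s$. Countably many unipotent elements generate a dense subgroup of $G^\circ$, and $G^\circ$ has trivial centralizer in $G$. So the measure is zero, and $\mu$ is concentrated on the trivial subgroup.

For $o\in D$, meeting the compact set $\{s\in G\setminus G^\circ:d(o,so)\leq1\}$ is a closed condition on subgroups. Its $\mu_i$-measure therefore tends to $0$. This completes the proof of (\ref{BS}).

Hence there are finitely many exceptions to general type in each dimension $n\geq3$. There are none for $n\geq108$ by \cite{Ma18}, so Conjecture 1 holds.
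\end{proof}

\begin{cor}
Up to scaling and isometry, there are only finitely many integral lattices $L$ of signature $(2,n)$, $n\geq3$, such that $\OO^+(L)\backslash D$ is not of general type.
\end{cor}

\begin{proof}
The group $\Gamma=\OO^+(L)$ acts absolutely irreducibly, so its $\Z$-span contains $c\End(L)$ for some integer $c\geq1$. Every $\Gamma$-stable lattice in $V_\R$ is then homothetic to one between $cL$ and $L$. So each conjugacy class of groups comes from finitely many lattices up to scaling.
\end{proof}

\begin{remark}
Inequality (\ref{ineq}) holds for every $\Gamma$. The limit (\ref{BS}) rests on a compactness argument, so the proof does not give a list of the exceptions.
\end{remark}

\section{Seshadri constants}

We combine the differentiation argument of Ein, K\"uchle and Lazarsfeld \cite{EKL95} (see also \cite{Na05}, \cite{AI20}) with one Hecke correspondence. That a small Seshadri constant at a very general point produces a foliation is an idea of Hwang and Keum \cite{HK03}.

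\begin{proof}[Proof of Theorem 4]
\step{I} Let $q$ be the least prime not dividing $N$, so that $q\ll\log N$. The lattice $L\otimes\Z_q$ is unimodular and splits off a hyperbolic plane. The element acting by $\mathrm{diag}(q^2,q^{-2})$ on this plane, and trivially on its complement, lifts to the spin group. By strong approximation there is $g\in\OO^+(V)$ which is $q$-adically close to this element, preserves $L\otimes\Z_p$ for all $p\neq q$, and is congruent to $1$ modulo $N$.

If $\gamma\in\Gamma$ is congruent to $1$ modulo $q^4$, then $g\gamma g^{-1}$ lies in $\OO^+(L)$ and is congruent to $\gamma$ modulo $N$. Hence it lies in $\Gamma$, and
\begin{equation}\label{index}
\beta:=[\Gamma:\Gamma\cap g^{-1}\Gamma g]\leq q^{4(n+2)^2}.
\end{equation}
No non-trivial power of $g$ lies in $\Gamma$, as $g$ has an eigenvalue that is not integral at $q$. So $\langle\Gamma,g\rangle$ is not discrete. The Lie algebra of its closure is non-zero and normalized by $\Gamma$, hence equal to $\g_\R$. The closure of its image in $G$ therefore contains $G^\circ$.

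\step{II} We use only weights divisible by an integer $k_0$ for which $\lambda^{k_0}$ descends to an ample line bundle on $X^*$. Let $\Bbbk\subset\C$ be a countable algebraically closed field of definition for $X^*$, $X^0$ and this bundle. Call $x\in X^0$ \emph{generic} if it lies on no proper subvariety defined over $\Bbbk$.

For a non-zero form $f$, let $P_{f,x}$ be its lowest Taylor term at $x$. It is a homogeneous polynomial on $T_xX$, defined up to a scalar. For $v\in T_xX$ put $\deg_vP=\max\{j:\partial_v^jP\neq0\}$. For $t>0$ let $\cT_t(x)$ be the span of the vectors $v$ such that
\begin{equation}\label{deg}
\deg_vP_{f,x}\leq tk\quad\text{for all $k$ and all non-zero $f\in M_k$.}
\end{equation}
This construction commutes with $\Aut(\C/\Bbbk)$, which is transitive on generic points. So $\cT_t(x)$ is defined over $\Bbbk(x)$, and is the value at $x$ of a rational distribution $\cT_t$ on $X$. We view $\cT_t$ as a $\Gamma$-invariant meromorphic distribution on $D$.

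For $f\in M_k$, the product of the $\beta$ translates of $g^*f$ under $\Gamma$ lies in $M_{\beta k}$. The function $\deg_v$ is non-negative and additive in products. Hence, if $v$ satisfies (\ref{deg}) at $x$, then $g_*v$ satisfies it at $gx$ with $\beta t$ in place of $t$. Thus
\begin{equation}\label{hecke}
\cT_t\subset\cT_{\beta t},\qquad g_*\cT_t\subset\cT_{\beta t}.
\end{equation}

\step{III} We show that $\cT_t\neq0$ for $t>\varepsilon(X)$. Let $x$ be generic. There is an irreducible curve $\Sigma\ni x$ with $\lambda\cdot\Sigma<t\mult_x\Sigma$, and we may take it to be defined over the algebraic closure of $\Bbbk(x)$. Spread it out to a family of pointed irreducible curves $(\Sigma_b,x_b)_{b\in B}$ satisfying the same inequality, with $b\mapsto x_b$ \'etale. The total space $\mathcal{Z}\subset B\times X^*$ is irreducible and dominates $X^*$.

Let $f\in M_k$ have order $p>tk$ at $x$. Since $x$ is generic, the spaces of forms of order at least $p$ at $x_b$ form a vector bundle near the given point of $B$. After shrinking $B$, we can therefore extend $f$ to a family $f_b$ with $\ord_{x_b}f_b\geq p$.

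A derivative of $f_b$ in $b$ of order less than $p-tk$ is a form of weight $k$ whose order at $x_b$ exceeds $tk$. So it vanishes on $\Sigma_b$. At a general point of $\mathcal{Z}$ the $B$-directions span the normal space, because $\mathcal{Z}\to X^*$ is submersive there. Hence the family vanishes to order at least $p-tk$ along $\mathcal{Z}$. By semicontinuity, $f$ has order at least $p-tk$ at every point of $\Sigma$ near $x$.

Let $v\neq0$ be tangent to a branch of $\Sigma$ at $x$. Rescaling at $x$ shows that $P_{f,x}$, which has degree $p$, has multiplicity at least $p-tk$ at $v$. This means that $\deg_vP_{f,x}\leq tk$. The same bound is trivial when $p\leq tk$, so $v\in\cT_t(x)$.

\step{IV} If $\cT_t$ and $\cT_{\beta t}$ have the same rank, then $g$ preserves $\cT_t$ by (\ref{hecke}). Hence $G^\circ$ preserves it, by Step I. The isotropy representation of $D$ is irreducible for $n\geq3$, so the rank is $0$ or $n$.

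Let $t>\varepsilon(X)$. By Step III, the ranks of $\cT_t,\cT_{\beta t},\cT_{\beta^2t},\dots$ are positive and increase strictly until they reach $n$. So $T_xX$ has a basis of vectors satisfying (\ref{deg}) with $\beta^{n-1}t$ in place of $t$. Every non-zero $f\in M_k$ then has $\ord_xf\leq n\beta^{n-1}tk$. Comparing the dimension of the space of jets with (\ref{HM}) gives
$$\vol(X)^{1/n}\leq n\beta^{n-1}\varepsilon(X).$$
With (\ref{index}) this is the lower bound. The upper bound is the general inequality $\varepsilon(X)^n\leq(\lambda^n)=\vol(X)$.

\step{V} By Theorem 2 and (\ref{BS}), for all but finitely many $\Gamma$ there is a non-zero $f\in S_k^{2r}$ for all large $k=nm$ with $m$ even. Choose $k$ such that $\lambda^k$ is a globally generated line bundle on $X^*$. By Proposition \ref{extend},
$$f\cdot M_k\subset S_{2k}^{\,r}\subset H^0(\bar X,2mK_{\bar X}).$$
So $2mK_{\bar X}-k\lambda$ is effective. A curve $\Sigma$ through a very general point of $\bar X$ is not contained in this divisor and moves in a covering family. Its geometric genus $p_g(\Sigma)$ therefore satisfies
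$$2p_g(\Sigma)-2\geq K_{\bar X}\cdot\Sigma\geq\tfrac n2\,\lambda\cdot\Sigma\geq\tfrac n2\,\varepsilon(X).$$
This is the last assertion of the theorem.
\end{proof}

In the following examples $\mathbb{U}$ is the hyperbolic plane, and the volumes are taken from \cite{GHS07b}.

\smallskip
\noindent\textbf{Example 1.} The moduli space of polarized K3 surfaces of degree $2s$ is defined by the stable orthogonal group of $2\mathbb{U}\oplus2E_8(-1)\oplus\langle-2s\rangle$, with $-1$ adjoined. It has dimension $19$, level $4s$ and volume $s^{10+o(1)}$. Its Seshadri constant is therefore $s^{10/19+o(1)}$, and a curve through a very general point has genus at least $s^{10/19-o(1)}$.

\smallskip
\noindent\textbf{Example 2.} The group $\OO^+(2\mathbb{U}\oplus\langle-2s\rangle)$ defines the quotient of the moduli space of $(1,s)$-polarized abelian surfaces by all Atkin--Lehner involutions. This threefold has level $4s$ and volume $s^{2+o(1)}$. It is of general type for all large $s$, and its Seshadri constant is $s^{2/3+o(1)}$.

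\end{document}
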